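\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
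\renewcommand{\Im}{\operatorname{Im}}

\title{Exact Embeddings of Pseudohermitian Manifolds into Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,T^{1,0}X,\alpha)$ be a compact, CR embeddable pseudohermitian manifold of dimension $2n+1$. Herrmann--Hsiao--Lamel showed that $(T^{1,0}X,\alpha)$ is a limit of structures induced by weighted spheres of growing dimension. We show that the structure itself is induced by a standard sphere. For every $r\in\N$ there is a CR embedding of class $\cC^r$ of $X$ into $\bS^{2N-1}$ which pulls the standard contact form back to $\alpha$, where $N$ depends only on $n$ and $r$. One can take $N=O(r^{n+1+\varepsilon})$, and the order $r^n$ is necessary. In the sphere of $\ell^2$ the embedding can be chosen $\cC^\infty$-smooth. As applications we improve the approximation theorem, we embed strictly pseudoconvex domains into balls with any finite boundary regularity, and we construct non-rational proper holomorphic maps between balls which are of class $\cC^r$ up to the boundary.
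\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of the Results}

\subsection{Introduction}
Throughout, $(X,T^{1,0}X)$ is a smooth, compact, connected, strictly pseudoconvex CR manifold of hypersurface type and of dimension $2n+1\geq 3$. We call it \emph{embeddable} if it has a smooth CR embedding into some $\C^d$. By Boutet de Monvel~\cite{Bou75} this is no restriction when $n\geq2$. The CR counterpart of the isometric embedding problem asks whether the image can be placed in the boundary $\bS^{2N-1}$ of the unit ball $\bB^N\subset\C^N$.

For $\cC^\infty$-smooth maps the answer is negative in general, by Forstneri\v{c}~\cite{Fo86} and Faran~\cite{Far88}. Positive results have been obtained by relaxing the problem in three ways.
\begin{itemize}
\item \emph{Changing the target.} Forn{\ae}ss~\cite{For76} replaced the sphere by a strictly convex hypersurface, and Herrmann--Hsiao--Marinescu--Shen~\cite{HHMS23} by a small perturbation of a sphere. Lempert~\cite{Lem82,Lem90} embedded real analytic hypersurfaces into an infinite dimensional sphere.
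\item \emph{Lowering the regularity.} Forstneri\v{c}~\cite{Fo86} and L{\o}w~\cite{Low85} embedded strictly pseudoconvex domains into balls by maps which are continuous up to the boundary. Stens{\o}nes~\cite{St96} constructed proper maps into balls which are H\"older continuous with any exponent less than $1/6$. This is the best regularity for general domains of which we are aware.
\item \emph{Changing the structure.} Following work of Loi--Placini~\cite{LP} on Sasakian manifolds, Herrmann--Hsiao--Lamel~\cite{HHL25} proved that $T^{1,0}X$, together with a given contact form, is a $\cC^\infty$-limit of structures induced by spheres whose dimensions tend to infinity.
\end{itemize}
We show that the obstruction disappears for every finite order of differentiability, with no change of the structure or of the target.

\begin{theorem}\label{thm:teaser}
For all $n,r\in\N$ there is $N\in\N$ such that every compact embeddable strictly pseudoconvex CR manifold of dimension $2n+1$ has a CR embedding of class $\cC^r$ into $\bS^{2N-1}$.
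\end{theorem}

This is a special case of our main result, in which the contact form is prescribed as well.

\subsection{Embedding of Pseudohermitian Manifolds}
A \emph{pseudohermitian manifold} is a triple $(X,T^{1,0}X,\alpha)$, where $\alpha$ is a smooth real one form with kernel $HX=\Re T^{1,0}X$ whose Levi form $\frac1{2i}d\alpha(U,\ol V)$ is positive definite on $T^{1,0}X$. Its Reeb vector field is denoted by $\cT$. The unit sphere of $\C^N$ or of $\ell^2$ carries the standard contact form
\[\alpha_{\bS}=\Im\langle dz,z\rangle=\frac1{2i}\sum_j(\ol z_j\,dz_j-z_j\,d\ol z_j).\]
A map of class $\cC^1$ into a complex Hilbert space is \emph{CR} if it is annihilated by $T^{0,1}X$.

\begin{theorem}\label{thm:main}
Let $n\in\N$ and $\varepsilon>0$. There is a constant $C_{n,\varepsilon}$ such that the following holds for every compact embeddable pseudohermitian manifold $(X,T^{1,0}X,\alpha)$ of dimension $2n+1$.
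\begin{itemize}
\item[(i)] For every $r\in\N$ there are $N\leq C_{n,\varepsilon}\,r^{n+1+\varepsilon}$ and a CR embedding $F\colon X\to\C^N$ of class $\cC^r$ with
\[F(X)\subset\bS^{2N-1}\quad\text{and}\quad F^*\alpha_{\bS}=\alpha .\]
\item[(ii)] There is a $\cC^\infty$-smooth CR embedding $F\colon X\to\ell^2$ with $|F|\equiv1$ and $F^*\alpha_{\bS}=\alpha$.
\end{itemize}
\end{theorem}

The bound on the dimension cannot be improved by much.

\begin{theorem}\label{thm:lower}
Let $r\geq3$. If every smooth compact strictly convex hypersurface in $\C^{n+1}$ has a CR embedding of class $\cC^r$ into $\bS^{2N-1}$, then
\[2N\binom{r+n+1}{n+1}\geq\binom{r+2n+1}{2n+1}-\binom{2n+3}{2}.\]
In particular $N\geq c_nr^n$ with a constant $c_n>0$.
\end{theorem}

Thus the least dimension $N(n,r)$ which works in Theorem~\ref{thm:main}~(i) for all $X$ satisfies $c_nr^n\leq N(n,r)\leq C_{n,\varepsilon}r^{n+1+\varepsilon}$. We do not close the remaining gap.

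\begin{problem}
Is $N(n,r)=O(r^n)$ as $r\to\infty$?
\end{problem}

\subsection{Approximation of Pseudohermitian Structures}
We call a pseudohermitian structure $(\mathcal V,\alpha')$ on $X$ \emph{analytically induced by $\bS^{2N-1}$} if there is a smooth embedding $G\colon X\to\bS^{2N-1}$ with real analytic image which is CR for $\mathcal V$ and satisfies $G^*\alpha_{\bS}=\alpha'$. CR structures are compared as sections of the Grassmann bundle of $\C TX$.

\begin{theorem}\label{thm:approx}
Let $(X,T^{1,0}X,\alpha)$ and $\varepsilon$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(i)] For every $r\in\N$ there are $N\leq C'_{n,\varepsilon}\,r^{n+1+\varepsilon}$ and a smooth family $\{(\mathcal V^t,\alpha^t)\}_{t_0<t<1}$ of structures, all analytically induced by the same sphere $\bS^{2N-1}$, which converges to $(T^{1,0}X,\alpha)$ in $\cC^r$-topology as $t\to1$.
\item[(ii)] For all large $N$ there is a structure $(\mathcal V^N,\alpha^N)$, analytically induced by $\bS^{2N-1}$, such that $(\mathcal V^N,\alpha^N)=(T^{1,0}X,\alpha)+O(N^{-\infty})$ in $\cC^\infty$-topology.
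\end{itemize}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[(1)] The main theorem of~\cite{HHL25} (Theorem~1.7 there) gives the error $O(k^{-1})$ in dimension $N=O(k^{n+1})$, that is, the rate $N^{-1/(n+1)}$. It uses weighted contact forms on the spheres, with weights of size $k$. Theorem~\ref{thm:approx} uses only the standard form. Its part (ii) gives a rate faster than every power, and its part (i) gives a dimension which is independent of the accuracy.
\item[(2)] The embeddings of~\cite{HHL25} also intertwine the Reeb vector fields asymptotically, and exactly in the Sasakian case. We make no such claim for our maps.
\end{itemize}
\end{remark}

\subsection{Embedding of Strictly Pseudoconvex Domains}

\begin{theorem}\label{thm:domain}
Let $M$ be a relatively compact, smoothly bounded, strictly pseudoconvex domain in a Stein manifold of dimension $n+1\geq2$. For all $r\in\N$ and $\varepsilon>0$ there are $N\leq C'_{n,\varepsilon}\,r^{n+1+\varepsilon}$ and an embedding $F\colon\ol M\to\C^N$ of class $\cC^r$ which restricts to a proper holomorphic map $M\to\bB^N$.
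\end{theorem}

By Forstneri\v{c}~\cite[Theorem~1.4]{Fo89}, a proper holomorphic map $\bB^{n+1}\to\bB^N$, $n\geq1$, is rational if it is of class $\cC^{N-n}$ up to the boundary near some boundary point. Continuity does not suffice, even in codimension one (Dor~\cite{Dor90}). It is a well-known question whether some finite regularity which is independent of the codimension implies rationality. Huang~\cite{Hu99} showed that $\cC^2$ does so in low codimension. In general the answer is negative.

\begin{corollary}\label{cor:balls}
For all $n,r\in\N$ and $\varepsilon>0$ there is a proper holomorphic embedding $\bB^{n+1}\to\bB^N$, $N\leq C'_{n,\varepsilon}\,r^{n+1+\varepsilon}$, which is of class $\cC^r$ on the closed ball and is not rational.
\end{corollary}

\subsection{Organization of the Paper}
Section~\ref{sec:idea} describes the method and its origins, and Section~\ref{sec:prelim} fixes notation and local coordinates. One step of the construction is carried out in Section~\ref{sec:step}. In Section~\ref{sec:iteration} we iterate this step and prove Theorem~\ref{thm:main}. The remaining results are proved in Section~\ref{sec:applications}.

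\section{Idea of the Proofs}\label{sec:idea}
We look for a CR map with $|F|^2=1$ and $\Im\langle\cT F,F\rangle=k$ for a large constant $k$, which is removed at the end. The map is a series $\sum_j\delta_j^{1/2}G_j$, where $G_j$ is a CR map of size one and of frequency $\lambda_j=k\Lambda^j$, and $\delta_j$ decreases geometrically. Each term removes most of the defect left by its predecessors. The series converges in $\cC^r$ if $\delta_{j+1}/\delta_j\ll\Lambda^{-2r}$. So every step has to be accurate to a high power of $\Lambda^{-1}$.

There are two main errors. First, a superposition of peak functions reproduces the defect only up to a smoothing operator. We invert this operator to high order by a finite Neumann series. Second, a new term has to share its coordinates with the much larger old terms. Near each point we place it orthogonally to the whole $K$-jet of the old map, which makes the mixed terms of relative size $\Lambda^{-K/2}$. This costs a number of dimensions which depends on $K$ but not on $j$. At high frequency every $X$ looks like the Heisenberg group, so this number does not depend on $X$ either.

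Several ingredients are borrowed. Adding peak functions in almost orthogonal directions is the method of~\cite{Fo86,Low85,St96}. The iteration is modelled on Nash~\cite{Na54}, and K\"all\'en~\cite{Ka78} improved the regularity in Nash's scheme by correcting the amplitudes to high order in large codimension. Peak functions are made CR by the Szeg\H{o} projection as in~\cite{Bou75}, and the comparison with the Heisenberg group goes back to Folland--Stein~\cite{FS74}. The aim of recovering $\alpha$ from a high frequency CR map comes from~\cite{HHMS23,HHL25}, as does the passage to level sets in Theorem~\ref{thm:approx}. Theorem~\ref{thm:lower} is a quantitative form of the jet count in~\cite{Fo86,Far88}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We fix $\beta\in(\frac12,1)$. The letters $c,C,C_0,C_1,\dots$ denote positive constants which depend only on $n$ and $\beta$. Constants $c_X,C_X$ may also depend on the pseudohermitian manifold and on the orders of differentiation and decay under consideration. The phrase ``for large $\lambda$'' refers to a threshold which may depend on $X$ and on the numerical parameters $K,R,\epsilon$, but not on points of $X$ or on the functions to which a statement is applied.

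For $\lambda\geq1$ let $h_\lambda$ be the Webster metric of $\lambda\alpha$. It equals $\frac\lambda2d\alpha(\cdot,J\cdot)$ on $HX$, and $\lambda^{-1}\cT$ is a unit normal to $HX$. We write $d_\lambda$ and $dV_\lambda=\lambda^{n+1}dV_1$ for its distance and volume. The Tanaka--Webster connection $\nabla$ is the same for all forms $\lambda\alpha$, and $\cT$ and all $h_\lambda$ are parallel (see~\cite[Chapter~1]{DT06}). For a smooth map $U$ from $X$ into a Hilbert space let $|\nabla^jU|_\lambda$ be the pointwise norm with respect to $h_\lambda$, and put
\[[U]_{j,\lambda}=\sup_X|\nabla^jU|_\lambda,\qquad\|U\|_{j,\lambda}=\max_{0\leq i\leq j}[U]_{i,\lambda}.\]
For $\Lambda\geq1$ we have $\Lambda h_\lambda\leq h_{\Lambda\lambda}\leq\Lambda^2h_\lambda$. Hence
\begin{equation}\label{eq:scale}
[U]_{j,\Lambda\lambda}\leq\Lambda^{-j/2}[U]_{j,\lambda},\qquad[U]_{j,1}\leq\lambda^j[U]_{j,\lambda}.
\end{equation}
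If the $K$-jet of $U$ vanishes at $y$, then integration along a shortest curve gives
\begin{equation}\label{eq:taylor}
|\nabla^iU(x)|_\lambda\leq d_\lambda(x,y)^{K+1-i}\,[U]_{K+1,\lambda},\qquad0\leq i\leq K+1 .
\end{equation}
Our equations involve the $\R^2$-valued quadratic form
\[q_\lambda(U)=\bigl(|U|^2,\ \lambda^{-1}\Im\langle\cT U,U\rangle\bigr).\]
It is additive on maps with values in mutually orthogonal complex subspaces. Let $q_\lambda(U,U')$ be the associated real symmetric bilinear form, and put $\cJ U=(U,\lambda^{-1}\cT U)$. Then $|q_\lambda(U,U')|\leq2|\cJ U||\cJ U'|$, and by the Leibniz rule
\begin{equation}\label{eq:leibniz}
|\nabla^jq_\lambda(U,U')|_\lambda\leq2^{j+1}\max_{i\leq j+1}|\nabla^iU|_\lambda\,\max_{i\leq j+1}|\nabla^iU'|_\lambda .
\end{equation}
Finally, $\one=(1,1)\in\R^2$.

\subsection{The Szeg\H{o} Projection and Holomorphic Extension}
We use two known consequences of embeddability. The first follows from the closed range of $\ol\partial_b$ (Kohn~\cite{Ko86}) and the regularity theory in~\cite{BS76}, \cite[Part~I]{Hs10}.

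\begin{theorem}\label{thm:szego}
The Szeg\H{o} projection $\Pi$ maps $\cC^\infty(X)$ continuously into the space of smooth CR functions. For every $j$ there is $j'$ with $\|u-\Pi u\|_{\cC^j}\leq C_X\|\ol\partial_bu\|_{\cC^{j'}}$ for all $u\in\cC^\infty(X)$.
\end{theorem}

Second, $X$ is the boundary of a relatively compact strictly pseudoconvex domain $M$ in a complex manifold (see~\cite[Section~3.3]{HHL25} and the references there). Every smooth CR function $u$ extends to a holomorphic function on $M$ which is smooth on $\ol M$ (Kohn--Rossi~\cite{KR65}). The extension is annihilated by the complex Laplacian of a Hermitian metric, so the maximum principle and Schauder estimates give
\begin{equation}\label{eq:extension}
\|u\|_{\cC^j(\ol M)}\leq C_X\|u\|_{\cC^{j+1}(X)},\qquad j\geq2 .
\end{equation}
Pairing with unit vectors shows that this also holds for $\C^N$-valued maps, with a constant independent of $N$. The extension is needed only in Section~\ref{sec:applications}.

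\subsection{The Heisenberg Group and Rescaled Charts}
Let $\bH=\C^n\times\R$ with the product $(z,t)(z',t')=(z+z',t+t'+2\Im\langle z,z'\rangle)$. Its CR structure is defined by the CR functions $z_1,\dots,z_n$ and $w=t+i|z|^2$, and its contact form is $\alpha_0=dt+i\sum(z_jd\ol z_j-\ol z_jdz_j)$. The left invariant vector fields are parallel, and the Reeb vector field is $\partial_t$. One computes
\begin{equation}\label{eq:wtranslate}
w(\eta^{-1}\xi)=w(\xi)-\ol{w(\eta)}-2i\langle z(\xi),z(\eta)\rangle .
\end{equation}
Let $\varrho(\xi)$ be the distance from $0$ to $\xi$ in the Webster metric of $\alpha_0$. It satisfies
\[\varrho\leq C|w|^{1/2},\qquad|z|\leq C\varrho,\qquad|w|\leq C(1+\varrho)^2,\]
and balls of radius $R\geq1$ have volume comparable to $R^{2n+2}$.

Let $p\in X$. Affine combinations of the components of a CR embedding realize a neighborhood of $p$ as a graph $\Im w=\phi(z,t)$, $t=\Re w$, with $p$ at the origin and $dw=\alpha$ at $p$. The Hermitian part in $z$ of the Hessian of $\phi$ is the Levi form. After a linear change of $z$ the quadratic part of $\phi$ is therefore $|z|^2+\Re(Q(z)+t\,l(z))+bt^2$, with $Q$ and $l$ holomorphic. We replace $w$ by $w-i(Q(z)+w\,l(z)+(b-1)w^2)$. This gives CR functions $z_p,w_p$ on a neighborhood $U_p$ such that $(z,t)=(z_p,\Re w_p)$ maps $U_p$ diffeomorphically onto a ball around $0$, and
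\begin{equation}\label{eq:normal}
(dw_p)_p=\alpha_p,\qquad\Im w_p=|z|^2+t^2+O(|(z,t)|^3)\geq\tfrac12|(z,t)|^2 .
\end{equation}
Locally the construction is smooth in $p$. By compactness we may assume that the radius of the ball is fixed, that all data are bounded in $\cC^\infty$ uniformly in $p$, and that they depend measurably on $p$. Let $\theta_{p,\lambda}$ be the inverse of the chart $(\lambda^{1/2}z_p,\lambda\Re w_p)$. It is defined on a subset of $\bH$ which exhausts $\bH$ as $\lambda\to\infty$.

\begin{lemma}\label{lem:charts}\leavevmode
\begin{itemize}
\item[(i)] As $\lambda\to\infty$, the pullbacks by $\theta_{p,\lambda}$ of $T^{1,0}X$, $\lambda\alpha$, $\lambda w_p$, $\lambda^{-1}\cT$, $h_\lambda$, $\nabla$ and $dV_\lambda$ converge to the corresponding objects on $\bH$ in $\cC^\infty_{\rm loc}$, uniformly in $p$. Distances converge locally uniformly. For fixed $R$ and large $\lambda$, the $d_\lambda$-ball of radius $R$ around $p$ lies in $\theta_{p,\lambda}(\{\varrho\leq R+1\})$.
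\item[(ii)] For $\lambda\geq1$ and $j\geq1$ we have on $U_p$
\[|\nabla^j(\lambda w_p)|_\lambda\leq C_X(1+\lambda|w_p|)^{1/2},\qquad d_\lambda(p,\cdot)\leq C_X(1+\lambda|w_p|).\]
\item[(iii)] For $\lambda\geq1$, every $d_\lambda$-ball of radius $R$ has $dV_\lambda$-volume at most $C_X(1+R)^{2n+2}$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Claim (i):} The rescaled graphing function $\lambda\phi(\lambda^{-1/2}z,\lambda^{-1}t)$ converges to $|z|^2$. So the CR structure converges, and so does its contact form normalized to have $dt$-coefficient one. The form $\lambda\alpha$ is a multiple of the latter by a factor which tends to one, because $\alpha_p=dt$. The other tensors and $\nabla$ are determined by finite jets of these data. The statements on distances follow because the limit metric is complete.

\underline{Claim (ii):} For $j\geq2$ the first estimate follows from \eqref{eq:scale}. Since $|dw_p-\alpha|_1\leq C_Xd_1(p,\cdot)$, we have
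\begin{equation}\label{eq:dw}
|\nabla(\lambda w_p)|_\lambda\leq1+C_X\lambda^{1/2}d_1(p,\cdot),
\end{equation}
and $d_1(p,\cdot)^2\leq C_X|w_p|$ by \eqref{eq:normal}. This settles $j=1$. The velocity $v$ of the coordinate segment from $0$ to $(z,t)$ satisfies $|v|_1\leq C_X|w_p|^{1/2}$ and $|\alpha(v)|\leq|t|+C_X|(z,t)|^2\leq C_X|w_p|$, where $w_p$ is evaluated at the end point. This bounds its $h_\lambda$-length.

\underline{Claim (iii):} If $R\geq c_X\lambda^{1/2}$, use the total volume of $X$. Otherwise a curve from $p$ of $h_\lambda$-length at most $R$ stays in $U_p$, and $d_1(p,\cdot)\leq\lambda^{-1/2}R$ along it. By \eqref{eq:dw} its end point satisfies $\lambda^{1/2}|z_p|\leq C_XR$ and $\lambda|w_p|\leq C_X(1+R)^2$. The set of such points has the stated volume.
\end{proof}

\section{One Step of the Construction}\label{sec:step}

\subsection{Wave Packets}
Fix a function $\chi\geq0$, $\chi\not\equiv0$, of Gevrey class $1/\beta$ with support in $[1,2]$, and put $\psi(w)=\int\chi(\tau)e^{i\tau w}d\tau$. By Plancherel's theorem in $t$, the integrals over $\bH$ of both components of $q_1(\psi\circ w)$ are positive. Replacing $\psi(w)$ by $\psi(sw)$ multiplies their ratio by $s$. Hence there are constant multiples $\psi_1,\psi_2$ of dilates of $\psi$ such that the CR functions $g_\nu=\psi_\nu\circ w$ satisfy
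\begin{equation}\label{eq:mass}
\int_{\bH}q_1(g_1)=(1,\tfrac12),\qquad\int_{\bH}q_1(g_2)=(1,\tfrac32).
\end{equation}
The $\psi_\nu$ are entire. Integrating by parts $l$ times gives $|w^l\psi_\nu^{(j)}(w)|\leq C^{j+l+1}\,l!^{1/\beta}$ for $\Im w\geq0$, and optimizing in $l$ gives
\begin{equation}\label{eq:psi}
|\psi_\nu^{(j)}(w)|\leq C^{j+1}e^{-c|w|^\beta},\qquad\Im w\geq0 .
\end{equation}
On $\bH$ we have $|\nabla w|\leq C(1+\varrho)$, $|\nabla^2w|\leq C$ and $\nabla^3w=0$. The chain rule for $j$ derivatives has at most $j^j$ terms, so
\begin{equation}\label{eq:model}
|\nabla^jg_\nu|\leq(C(j+1))^{j+1}(1+\varrho)^je^{-c\varrho^{2\beta}} .
\end{equation}
Since $2\beta>1$, it follows for $K\geq2$ and $j\leq K+1$ that
\begin{equation}\label{eq:moments}
\int_{\bH}(1+\varrho)^{2K+2n+5}|\nabla^jg_\nu|^2\leq K^{CK}.
\end{equation}

Let $\sigma_p\in\cC^\infty_c(U_p)$ be a fixed cut-off function of the coordinates which equals one near $p$. We define smooth CR functions on $X$, depending on $\lambda$, by
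\[g_{\nu,p}=\Pi\bigl(\sigma_p\,\psi_\nu(\lambda w_p)\bigr),\qquad\nu=1,2,\quad p\in X .\]

\begin{lemma}\label{lem:packets}\leavevmode
\begin{itemize}
\item[(i)] For all $j,l$ and $\lambda\geq1$ we have $|\nabla^jg_{\nu,p}(x)|_\lambda\leq C_X(1+d_\lambda(x,p))^{-l}$.
\item[(ii)] Put $\theta=\theta_{y,\lambda}$. As $\lambda\to\infty$, the function $\xi\mapsto g_{\nu,\theta(\eta)}(\theta(\xi))-g_\nu(\eta^{-1}\xi)$ tends to zero in $\cC^\infty_{\rm loc}(\bH)$, uniformly for $y\in X$ and for $\eta$ in compact sets.
\item[(iii)] If $\omega$ is a continuous function of polynomial growth, then uniformly in $x$
\[\int_X\omega(d_\lambda(x,p))\,|\nabla^jg_{\nu,p}(x)|_\lambda^2\,dV_\lambda(p)\longrightarrow\int_{\bH}\omega(\varrho)\,|\nabla^jg_\nu|^2 .\]
\end{itemize}
\end{lemma}

\begin{proof}
On the support of $d\sigma_p$ we have $|w_p|\geq c_X$. By \eqref{eq:psi} and Theorem~\ref{thm:szego},
\[g_{\nu,p}=\sigma_p\psi_\nu(\lambda w_p)+O(\lambda^{-\infty})\]
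in $\cC^\infty(X)$, uniformly in $p$. The first term satisfies (i) by \eqref{eq:psi} and Lemma~\ref{lem:charts}~(ii). So does the remainder, because $d_\lambda\leq C_X\lambda$.

For $\eta=0$, (ii) follows from Lemma~\ref{lem:charts}~(i). In general take sequences $\lambda_i\to\infty$, $y_i\in X$ and $\eta_i\to\eta$, and put $p_i=\theta_{y_i,\lambda_i}(\eta_i)$. The transition maps $\theta_{p_i,\lambda_i}^{-1}\circ\theta_{y_i,\lambda_i}$ send $\eta_i$ to $0$, and they are isometries between metrics which converge smoothly. So a subsequence converges in $\cC^\infty_{\rm loc}$ to a map which preserves the pseudohermitian structure of $\bH$ and sends $\eta$ to $0$. Such a map preserves $\nabla$ and is therefore determined by its $1$-jet at $\eta$. Hence it is $\xi\mapsto\eta^{-1}\xi$ followed by a unitary rotation in $z$. Since $g_\nu$ is invariant under rotations, (ii) follows from the case $\eta=0$ at the points $p_i$.

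By (i) and Lemma~\ref{lem:charts}~(iii), the part of the integral in (iii) where $d_\lambda(x,p)>R$ tends to zero as $R\to\infty$, uniformly in $x$ and $\lambda$. On the remaining part apply (ii) with $y=x$ and $\xi=0$, and substitute $\eta\mapsto\eta^{-1}$.
\end{proof}

\subsection{Superposition in a Hilbert Space}
For a measurable map $a=(a_1,a_2)\colon X\to[0,1]^2$ we define
\[\cG_a\colon X\to L^2(X,dV_\lambda)^2,\qquad\cG_a(x)=\bigl(p\mapsto\sqrt{a_\nu(p)}\,g_{\nu,p}(x)\bigr)_{\nu=1,2}.\]
This is a smooth CR map, and
\[q_\lambda(\cG_a)=\sum_\nu\int_Xa_\nu(p)\,q_\lambda(g_{\nu,p})\,dV_\lambda(p).\]
By Lemma~\ref{lem:packets}, Lemma~\ref{lem:charts}~(iii) and \eqref{eq:moments} we have, uniformly in $a$,
\begin{equation}\label{eq:Gbounds}
\|\cG_a\|_{j,\lambda}\leq C_X\ \text{ for all }\lambda\geq1,\qquad\|\cG_a\|_{K+1,\lambda}\leq K^{CK}\ \text{ for large }\lambda .
\end{equation}

\begin{proposition}\label{pro:hilbert}
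There is a constant $C_0$ with the following property. Let $K\geq2$ and $\epsilon>0$. For large $\lambda$ and every smooth $f\colon X\to\R^2$ with $\sup|f-\one|\leq K^{-C_0K}$ there is a measurable map $a\colon X\to[0,1]^2$ with
\[\sup_X|q_\lambda(\cG_a)-f|\leq K^{C_0K}[f]_{K,\lambda}+\epsilon .\]
\end{proposition}

\begin{proof}
Let $\ell_1,\ell_2$ be the basis dual to the two vectors in \eqref{eq:mass}, so that $\ell_\nu(\one)=\frac12$. For $\R^2$-valued functions on $X$ and on $\bH$, respectively, put
\[S_\lambda f=\sum_\nu\int_X\ell_\nu(f(p))\,q_\lambda(g_{\nu,p})\,dV_\lambda(p),\qquad S_0f(\xi)=\int_{\bH}\kappa(\zeta)f(\xi\zeta^{-1})\,d\zeta .\]
Here $\kappa=\sum_\nu q_1(g_\nu)\otimes\ell_\nu$ is a matrix valued function with $\int\kappa=I$. The operator $S_0$ acts on continuous functions of polynomial growth.

By Lemma~\ref{lem:packets}, the norm of $S_\lambda$ on bounded functions is at most $C$ for large $\lambda$. Splitting the integral as in the proof of that lemma gives the following.
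\begin{itemize}
\item[$(*)$] Let $\lambda_i\to\infty$ and $\theta_i=\theta_{x_i,\lambda_i}$. If the $f_i$ are uniformly bounded and $f_i\circ\theta_i\to f$ locally uniformly, then $(S_{\lambda_i}f_i)\circ\theta_i\to S_0f$ locally uniformly.
\end{itemize}
In particular $S_\lambda\one\to\one$ uniformly. Given $f$ as in the statement, put
\[b=\sum_{l=0}^{2K-1}(I-S_\lambda)^lf,\qquad a_\nu=\ell_\nu(b).\]
Then $\sup|b-\one|\leq C^K\sup|f-\one|+o(1)$ as $\lambda\to\infty$. So $0\leq a_\nu\leq1$ if $C_0$ and $\lambda$ are large. Moreover,
\[q_\lambda(\cG_a)=S_\lambda b=f-(I-S_\lambda)^{2K}f .\]

Suppose that the desired estimate fails for functions $f_i$ at points $x_i$, with $\lambda_i\to\infty$. Since $|(I-S_{\lambda_i})^{2K}f_i|\leq C^K$, the numbers $[f_i]_{K,\lambda_i}$ are bounded, and we may assume that they converge to some $\mu\geq0$. By Lemma~\ref{lem:charts}~(i) and the interpolation inequalities, $f_i\circ\theta_i$ is bounded in $\cC^K_{\rm loc}$. We pass to a subsequence which converges in $\cC^{K-1}_{\rm loc}$ to a bounded function $f$. Then $(*)$ gives
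\begin{equation}\label{eq:contra}
|(I-S_0)^{2K}f(0)|\geq K^{C_0K}\mu+\epsilon .
\end{equation}
In a left invariant orthonormal frame, $\nabla^{K-1}f$ is Lipschitz with constant $\mu$. The lines $s\mapsto s\xi$ are geodesics of $\nabla$ of speed at most $C(1+\varrho(\xi))^2$. So the Taylor polynomial $P$ of $f$ at $0$ of degree $K-1$ satisfies
\[|f-P|\leq\mu\,C^K(1+\varrho)^{2K}.\]
Give $z$ the weight $1$ and $t$ the weight $2$. The polynomial $P(\xi\zeta^{-1})-P(\xi)$ has lower weighted degree in $\xi$ than $P$, and the same is true for any polynomial in place of $P$. Since $\int\kappa=I$, the operator $I-S_0$ lowers the weighted degree. Hence $(I-S_0)^{2K}P=0$.

For $1\leq l\leq2K$ we have $(1+\varrho(\zeta_1\cdots\zeta_l))^{2K}\leq l^{2K}\sum_i(1+\varrho(\zeta_i))^{2K}$. With \eqref{eq:moments} this gives
\[|S_0^l(f-P)(0)|\leq\mu\,C^Kl^{2K+1}\|\kappa\|_{L^1}^{l-1}\int_{\bH}(1+\varrho)^{2K}|\kappa|\leq K^{CK}\mu .\]
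Expanding $(I-S_0)^{2K}(f-P)$ we find $|(I-S_0)^{2K}f(0)|\leq K^{CK}\mu$. This contradicts \eqref{eq:contra} if $C_0$ is large enough.
\end{proof}

\subsection{Reduction to Finitely Many Dimensions}
We now replace $\cG_a$ by a map into a space of fixed dimension which is almost orthogonal to a given map $H$.

\begin{proposition}\label{pro:finite}
Let $A$ be large enough, depending only on $n$ and $\beta$. For $K\geq2$ put $\Gamma=K^{AK}$. There is an integer $m\leq C(AK\log K)^{(n+1)/\beta}$, independent of $X$, with the following property. For large $\lambda$, every measurable $a\colon X\to[0,1]^2$ and every smooth CR map $H\colon X\to\C^m$, there is a smooth CR map $G\colon X\to\C^m$ with
\begin{itemize}
\item[(i)] $\sup_X|q_\lambda(G)-q_\lambda(\cG_a)|\leq\Gamma^{-10}$,
\item[(ii)] $\|G\|_{K+1,\lambda}\leq\Gamma$,
\item[(iii)] $\|q_\lambda(G,H)\|_{K,\lambda}\leq\Gamma\,[H]_{K+1,\lambda}$.
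\end{itemize}
\end{proposition}

\begin{proof}
The constants in this proof do not depend on $A$. Let $R\geq2$, to be chosen at the end. We take $\lambda$ large and write $d=d_\lambda$. Choose a maximal $R$-separated set $\cY\subset X$ and a measurable partition $X=\bigcup_{y\in\cY}X_y$ with $d(p,y)\leq R$ for $p\in X_y$. Then $\cG_a=\sum_y\cG_y$, where the maps $\cG_y$ take values in the mutually orthogonal spaces $L^2(X_y)^2$.

\smallskip\noindent\textbf{Claim 1.} \emph{Each $X_y$ has volume at most $CR^{2n+2}$. At most $C$ points of $\cY$ lie within distance $4R$ of a given one. For all $x\in X$ we have $\sum_y(1+d(x,y))^{-2n-3}\leq C$.}

The open balls of radius $R/2$ around the points of $\cY$ are disjoint, so the first two statements follow from Lemma~\ref{lem:charts}~(i) by comparing volumes. The unit balls around these points are disjoint as well and have volume at least $c$. So the sum is at most $C\int_X(1+d(x,p))^{-2n-3}dV_\lambda(p)$. By Lemma~\ref{lem:charts}~(i) and (iii), this integral converges uniformly in $x$ to the finite integral $\int_{\bH}(1+\varrho)^{-2n-3}$.

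\smallskip\noindent\textbf{Claim 2.} \emph{For all $x\in X$ we have}
\begin{gather}
\sum_y(1+d(x,y))^{K+1}\max_{j\leq K+1}|\nabla^j\cG_y(x)|_\lambda\leq(KR)^{CK},\label{eq:sum1}\\
\sum_y|\cJ\cG_y(x)|\leq CR^C,\qquad\sum_{d(x,y)>2R}|\cJ\cG_y(x)|\leq Ce^{-cR^{2\beta}}.\label{eq:sum2}
\end{gather}

For weights $\omega_y\geq0$, Claim~1 and the Cauchy--Schwarz inequality give
\[\Bigl(\sum_y\omega_y|\nabla^j\cG_y(x)|_\lambda\Bigr)^2\leq C\sum_{y,\nu}\omega_y^2\,(1+d(x,y))^{2n+3}\int_{X_y}|\nabla^jg_{\nu,p}(x)|_\lambda^2\,dV_\lambda(p).\]
For $p\in X_y$ we have $1+d(x,y)\leq(1+R)(1+d(x,p))$, and $d(x,y)>2R$ implies $d(x,p)>R$. Now Lemma~\ref{lem:packets}~(iii) and \eqref{eq:moments} give \eqref{eq:sum1}. The same lemma and \eqref{eq:model} with $j\leq1$ give \eqref{eq:sum2}; for the last sum, majorize the indicator function of $[R,\infty)$ by a continuous function which vanishes on $[0,R-1]$.

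\smallskip\noindent\textbf{Claim 3.} \emph{There are subspaces $\cH_y\subset L^2(X_y)^2$ of dimension at most $CR^{2n+2}$ whose orthogonal projections $\pi_y$ satisfy}
\[|\cJ(1-\pi_y)\cG_y(x)|\leq CR^{n+1}e^{-R^2}\qquad\text{if }d(x,y)\leq2R .\]

Write $x=\theta_{y,\lambda}(\xi)$ and $p=\theta_{y,\lambda}(\eta)$ for $p\in X_y$. Then $\varrho(\xi),\varrho(\eta)\leq3R$, so $|w(\eta^{-1}\xi)|\leq CR^2$. By Lemma~\ref{lem:packets}~(ii), the values $g_{\nu,p}(x)$ and $\lambda^{-1}\cT g_{\nu,p}(x)$ differ from $\psi_\nu(w(\eta^{-1}\xi))$ and $\psi'_\nu(w(\eta^{-1}\xi))$ by at most $e^{-R^2}$.

By \eqref{eq:psi} we have $|\psi_\nu^{(j)}(0)|\leq C^{j+1}$. So if $C_1$ is large, the Taylor polynomials of $\psi_\nu$ and $\psi_\nu'$ of degree $L=\lceil C_1R^2\rceil$ approximate these functions on $\{|w|\leq CR^2\}$ up to $Ce^{-R^2}$. By \eqref{eq:wtranslate}, their values at $w(\eta^{-1}\xi)$ are, for fixed $\xi$, polynomials of degree at most $L$ in the $n+1$ variables $\ol{z(\eta)},\ol{w(\eta)}$. Let $\cH_y$ consist of all pairs $(\sqrt{a_1}P_1,\sqrt{a_2}P_2)$ on $X_y$, where $P_1,P_2$ are such polynomials. Its dimension is at most $2\binom{L+n+1}{n+1}$, and the estimate follows from the bound on the volume of $X_y$.

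\smallskip\noindent\textbf{Construction of $G$.}
Let $E_y\subset\C^m$ be the complex span of the derivatives of $H$ at $y$ of orders $0,\dots,K$. If $L_1,\dots,L_n$ is a local frame of $T^{1,0}X$, every differential operator of order at most $K$ is a combination of ordered monomials $L^I\cT^l\ol L{}^{I'}$ of order at most $K$. Those with $I'\neq0$ annihilate $H$. Hence $\dim E_y\leq\binom{K+n+1}{n+1}$.

Put $m=\binom{K+n+1}{n+1}+\lceil C_2R^{2n+2}\rceil$ with $C_2$ large. By Claims~1 and~3 we can choose, one after another, complex linear isometries $V_y\colon\cH_y\to\C^m$ such that the range of $V_y$ is orthogonal to $E_y$, and also to the range of $V_{y'}$ whenever $0<d(y,y')\leq4R$. Define
\[G=\sum_{y\in\cY}V_y\pi_y\cG_y .\]
This is a smooth CR map, since $V_y$ and $\pi_y$ are constant linear maps.

\smallskip\noindent\textbf{The estimates.}
Fix $x$ and split $G=G'+G''$, where $G'$ is the sum over the $y$ with $d(x,y)\leq2R$. The terms of $G'$ take values in mutually orthogonal subspaces. Therefore
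\[q_\lambda(\cG_a)-q_\lambda(G')=\sum_{d(x,y)\leq2R}q_\lambda((1-\pi_y)\cG_y)+\sum_{d(x,y)>2R}q_\lambda(\cG_y).\]
Also $q_\lambda(G)-q_\lambda(G')=2q_\lambda(G',G'')+q_\lambda(G'')$. Evaluating at $x$ and using Claim~1, Claim~3 and \eqref{eq:sum2}, we obtain
\[\sup_X|q_\lambda(G)-q_\lambda(\cG_a)|\leq Ce^{-cR^{2\beta}}.\]
So (i) holds for $R=(C_3AK\log K)^{1/(2\beta)}$ with $C_3$ large. This choice also gives the bound on $m$.

By \eqref{eq:sum1} we have $\|G\|_{K+1,\lambda}\leq(KR)^{CK}$. Let $P_y$ be the orthogonal projection of $\C^m$ onto the range of $V_y$. Then
\[q_\lambda(G,H)=\sum_yq_\lambda(V_y\pi_y\cG_y,P_yH),\]
and the $K$-jet of $P_yH$ vanishes at $y$. Hence \eqref{eq:taylor}, \eqref{eq:leibniz} and \eqref{eq:sum1} give
\[\|q_\lambda(G,H)\|_{K,\lambda}\leq2^{K+1}(KR)^{CK}[H]_{K+1,\lambda}.\]
Since $R\leq C_3AK^2$, we have $2^{K+1}(KR)^{CK}\leq K^{C_4K(1+\log A)}$. For large $A$ this is at most $\Gamma$ for all $K\geq2$, which proves (ii) and (iii).
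\end{proof}

\section{The Iteration}\label{sec:iteration}

\subsection{Admissible Triples}
We fix $A\geq\max(C_0,1)$ so large that Proposition~\ref{pro:finite} holds and that the bound $K^{CK}$ in \eqref{eq:Gbounds} is at most $K^{AK}$. For $K\geq14$ put
\[\Gamma=\Gamma_K=K^{AK},\qquad\gamma=\gamma_K=\Gamma^{-6},\qquad\Lambda=\Lambda_K=K^{40A}.\]
Then $\Lambda^{K/2}=\Gamma^{20}$, $\Lambda\leq\Gamma^3$ and $\Gamma\geq2^{K+2}$. Choose $\lambda_K^*\geq1$ such that for $\lambda\geq\lambda_K^*$ we have Proposition~\ref{pro:hilbert} with $\epsilon=\Gamma^{-10}$, Proposition~\ref{pro:finite}, and $\|\cG_a\|_{K+1,\lambda}\leq\Gamma$ for all $a$. Let $k\geq1$ be a constant.

\begin{definition}
Let $F$ be a smooth CR map from $X$ into a Hilbert space, $\lambda\geq1$ and $\delta>0$. The \emph{defect} of the triple $(F,\lambda,\delta)$ is
\[D=\delta^{-1}\bigl((1,k/\lambda)-q_\lambda(F)\bigr).\]
The triple is \emph{$K$-admissible} if $\lambda\geq\lambda_K^*$, $\ \sup|D-\one|\leq\frac12\Gamma^{-1}$ and $[D]_{K,\lambda}\leq\Gamma^{-9}$.
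\end{definition}

Given a $K$-admissible triple, put $f=D-\gamma(1,\Lambda)$. The subtracted constant is the part of the defect which is kept for the next step. Since $\gamma|(1,\Lambda)|\leq2\Gamma^{-3}$, we have $\sup|f-\one|\leq\Gamma^{-1}$. So Proposition~\ref{pro:hilbert} provides $a$ with
\begin{equation}\label{eq:choice}
\sup|q_\lambda(\cG_a)-f|\leq\Gamma^{-8}+\Gamma^{-10}.
\end{equation}

\begin{lemma}\label{lem:step}
Let $(F,\lambda,\delta)$ be $K$-admissible and let $a$ satisfy \eqref{eq:choice}. Let $F'$ be a smooth CR map such that $E=\delta^{-1}(q_\lambda(F')-q_\lambda(F))$ satisfies
\[\sup|E-q_\lambda(\cG_a)|\leq2\Gamma^{-10},\qquad[E]_{K,\lambda}\leq\Gamma^3 .\]
Then $(F',\Lambda\lambda,\gamma\delta)$ is $K$-admissible. For all $K'\geq K$ its defect $D'$ satisfies
\begin{equation}\label{eq:recursion}
\sup|D'-\one|\leq2\Gamma^{-2},\qquad[D']_{K',\Lambda\lambda}\leq\Gamma^{-14}\bigl([D]_{K',\lambda}+[E]_{K',\lambda}\bigr).
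\end{equation}
\end{lemma}

\begin{proof}
With $\Delta=\operatorname{diag}(1,\Lambda^{-1})$ we have $q_{\Lambda\lambda}=\Delta q_\lambda$. Hence
\[D'=\gamma^{-1}\Delta(D-E)=\one+\gamma^{-1}\Delta(f-E).\]
Since $|f-E|\leq2\Gamma^{-8}$, the first inequality follows. The second follows from \eqref{eq:scale} and $\gamma^{-1}\Lambda^{-K'/2}\leq\Gamma^{-14}$. For $K'=K$ its right-hand side is at most $2\Gamma^{-11}\leq\Gamma^{-9}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We prove the following more precise statement.

\begin{theorem}\label{thm:relative}
Let $Z\colon X\to\C^d$ be a smooth CR map.
\begin{itemize}
\item[(i)] Let $r\in\N$, and let $m$ be the integer of Proposition~\ref{pro:finite} for $K=14r$. There are $\epsilon_0>0$ and a map $H\colon X\to\C^{m+1}$, which is a $\cC^r$-limit of smooth CR maps, such that $F=(\epsilon_0Z,H)$ satisfies $|F|\equiv1$ and $F^*\alpha_{\bS}=\alpha$.
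\item[(ii)] The same holds with a smooth CR map $H\colon X\to\ell^2$.
\end{itemize}
\end{theorem}

\begin{proof}
It suffices to find, for some $k\geq1$, a map $\hat F$ of the stated form, with $\C^m$ in place of $\C^{m+1}$, such that
\begin{equation}\label{eq:goal}
|\hat F|^2=1,\qquad\Im\langle\cT\hat F,\hat F\rangle=k .
\end{equation}
Indeed, for $L\in T^{1,0}X$ we then have $\ol L\hat F=0$ and $\langle L\hat F,\hat F\rangle=L|\hat F|^2=0$. So $\hat F^*\alpha_{\bS}$ vanishes on $HX$ and equals $k\alpha$. The map $F=(k^{-1/2}\hat F,\sqrt{1-1/k})$ is then as required.

\smallskip
\underline{Proof of (i):} Put $K=14r$, $k=\lambda_K^*$, $\lambda_j=k\Lambda^j$ and $\delta_j=\gamma^j$. We construct smooth CR maps $H_j\colon X\to\C^m$ such that, with $F_j=(\epsilon_0Z,H_j)$, the triple $(F_j,\lambda_j,\delta_j)$ is $K$-admissible and
\begin{equation}\label{eq:Hj}
[H_j]_{K+1,\lambda_j}\leq\Gamma^{-15}\delta_j^{1/2}.
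\end{equation}
Take $H_0=0$. The defect of $(F_0,k,1)$ is $\one-\epsilon_0^2q_k(Z)$, so this triple is $K$-admissible for small $\epsilon_0$.

Given $H_j$, choose $a$ as in \eqref{eq:choice}. Let $G_j$ be the map of Proposition~\ref{pro:finite} for $\lambda_j$, $a$ and $H_j$, and put
\[H_{j+1}=H_j+\delta_j^{1/2}G_j .\]
In the notation of Lemma~\ref{lem:step},
\[E=q_{\lambda_j}(G_j)+2\delta_j^{-1/2}q_{\lambda_j}(G_j,H_j).\]
By \eqref{eq:Hj} and Proposition~\ref{pro:finite}~(iii), the second term has $\|\cdot\|_{K,\lambda_j}$-norm at most $2\Gamma^{-14}$. The first term is within $\Gamma^{-10}$ of $q_{\lambda_j}(\cG_a)$, and its $\|\cdot\|_{K,\lambda_j}$-norm is at most $2^{K+1}\Gamma^2$ by \eqref{eq:leibniz}. So Lemma~\ref{lem:step} applies, and the new triple is $K$-admissible. By \eqref{eq:scale},
\[[H_{j+1}]_{K+1,\lambda_{j+1}}\leq\Gamma^{-20}(\Gamma^{-15}+\Gamma)\,\delta_j^{1/2}\leq2\Gamma^{-16}\delta_{j+1}^{1/2}.\]
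This gives \eqref{eq:Hj} for $j+1$ and completes the induction.

Again by \eqref{eq:scale},
\[\|H_{j+1}-H_j\|_{r,1}\leq\Gamma\delta_j^{1/2}\lambda_j^r=\Gamma k^r(\gamma^{1/2}\Lambda^r)^j,\qquad\gamma^{1/2}\Lambda^r=K^{A(40r-3K)}<1 .\]
So $F_j$ converges in $\cC^r$ to a CR map $\hat F$. The defects are bounded by $2$, which gives
\begin{equation}\label{eq:limit}
\bigl|1-|F_j|^2\bigr|\leq2\delta_j,\qquad\bigl|k-\Im\langle\cT F_j,F_j\rangle\bigr|\leq2\lambda_j\delta_j .
\end{equation}
Both bounds tend to zero, because $\gamma\Lambda\leq\Gamma^{-3}$. This proves \eqref{eq:goal}.

\smallskip
\underline{Proof of (ii):} We start with $k=\lambda_{14}^*$ and the $14$-admissible triple $(\epsilon_0Z,k,1)$. Given a $K$-admissible triple $(F_j,\lambda_j,\delta_j)$, choose $a$ as in \eqref{eq:choice} and put
\[F_{j+1}=F_j\oplus\delta_j^{1/2}\cG_a,\qquad\lambda_{j+1}=\Lambda_K\lambda_j,\qquad\delta_{j+1}=\gamma_K\delta_j,\]
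using a new orthogonal summand of the target. Now $E=q_{\lambda_j}(\cG_a)$, so Lemma~\ref{lem:step} applies by \eqref{eq:leibniz}.

We claim that after finitely many such steps the triple is $(K+1)$-admissible. Eventually $\lambda_j\geq\lambda_{K+1}^*$, and from then on $[E]_{K+1,\lambda_j}\leq\Gamma_{K+1}^3$. Note that $\Gamma_{K+1}\leq\Gamma_K^{9/8}$ for $K\geq14$. So by \eqref{eq:recursion} the defects $D_j$ satisfy
\[\limsup_{j\to\infty}\,[D_j]_{K+1,\lambda_j}\leq2\Gamma_K^{-14}\Gamma_{K+1}^3<\Gamma_{K+1}^{-9},\qquad\sup|D_j-\one|\leq2\Gamma_K^{-2}\leq\tfrac12\Gamma_{K+1}^{-1}.\]
This proves the claim. When that point is reached we replace $K$ by $K+1$ and continue.

The value $K_j$ used in step $j$ thus tends to infinity. For every $r$, \eqref{eq:scale} and the first estimate in \eqref{eq:Gbounds} bound the $\cC^r$-norm of the $j$-th summand by $C_X\delta_j^{1/2}\lambda_j^r$. The quotient of consecutive bounds is $K_j^{A(40r-3K_j)}$, which tends to zero. Hence $F_j$ converges in $\cC^\infty$ to a CR map $\hat F$ with values in a separable Hilbert space, and \eqref{eq:limit} gives \eqref{eq:goal}.
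\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $Z\colon X\to\C^d$ be a smooth CR embedding. If $d>2n+2$, the complex lines spanned by secants and by tangent vectors of $Z(X)$ form a null set in $\C\mathbb P^{d-1}$, since $2d-2>4n+2$. Projecting along any other line gives a CR embedding into $\C^{d-1}$. So we may assume $d=2n+2$.

Choose $\beta$ with $(n+1)/\beta<n+1+\varepsilon$ and apply Theorem~\ref{thm:relative}. The resulting maps are embeddings because $Z$ is one. In case (i) the dimension of the target is $2n+3+m\leq C_{n,\varepsilon}r^{n+1+\varepsilon}$.
\end{proof}

\section{Applications and the Lower Bound}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:approx}}
Write $X=bM$. For (i), let $F$ be the embedding just constructed, with $r+2$ in place of $r$. It is a $\cC^{r+2}$-limit of smooth CR maps. By \eqref{eq:extension} it extends to a map of class $\cC^{r+1}$ on $\ol M$ which is holomorphic on $M$.

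For (ii), let $F$ be the map of Theorem~\ref{thm:main}~(ii). Expand it as $F=\sum_lc_l\phi_l$, $c_l\in\ell^2$, in eigenfunctions of the Laplacian of $h_1$, ordered by their eigenvalues. Let $\pi_N$ be the orthogonal projection onto an $N$-dimensional subspace which contains $c_1,\dots,c_N$. Then $\pi_NF$ is CR. Since $F$ is smooth, Weyl's law and the Sobolev inequalities give
\[F-\pi_NF=(1-\pi_N)\sum_{l>N}c_l\phi_l=O(N^{-\infty})\quad\text{in }\cC^\infty(X).\]
By \eqref{eq:extension}, $F$ extends smoothly to $\ol M$, holomorphically on $M$, and $F-\pi_NF=O(N^{-\infty})$ in $\cC^\infty(\ol M)$.

In both cases put $u=|F|^2$. Then $u=1$ on $X$, and $u\leq1$ on $M$ by the maximum principle. Along $X$ we have $du\neq0$, because $\Im\partial u$ restricts to $\alpha$. There $dF$ is complex linear and injective on a real hyperplane, hence injective. So there is a collar $X\times[0,s_0]\subset\ol M$, with coordinates $(x,s)$, on which $F$ is an embedding and $\partial_su<0$.

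In case (i) let $\tilde F=F$ and let $t<1$ be close to $1$. In case (ii) let $\tilde F=\pi_NF$ with $N$ large, and $t=\min_X|\tilde F|^2-e^{-N}$. Then $\tilde F$ is an embedding of the collar, and the level set $\{|\tilde F|^2=t\}$ in the collar is the graph of a smooth function $\varphi\colon X\to(0,s_0)$. Put
\[G(x)=t^{-1/2}\tilde F(x,\varphi(x)).\]
Its image is the transversal intersection of a complex submanifold of $\C^N$ with $\bS^{2N-1}$, so it is real analytic. Let $\mathcal V$ be the CR structure of the graph, transported to $X$, and let $\alpha'=G^*\alpha_{\bS}$. Then $(\mathcal V,\alpha')$ is a pseudohermitian structure analytically induced by $\bS^{2N-1}$. It is given by smooth expressions in $t$, the $1$-jet of $\varphi$, and the $1$-jet of $\tilde F$ along the graph. For $t=1$, $\varphi=0$ and $\tilde F=F$ these expressions give $(T^{1,0}X,\alpha)$.

In case (i) the implicit function theorem shows that $\varphi$ is a $\cC^{r+1}$ function of $(x,t)$ up to $t=1$, where it vanishes, and that it is smooth for $t<1$. So the structures converge in $\cC^r$-topology. In case (ii) we have $|\tilde F|^2-t=u-1+O(N^{-\infty})$ in $\cC^\infty$ on the collar. Implicit differentiation gives $\varphi=O(N^{-\infty})$ in $\cC^\infty(X)$, and the assertion follows.\qed

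\subsection{Proof of Theorem~\ref{thm:domain} and Corollary~\ref{cor:balls}}
Let $Z$ be a holomorphic embedding of the Stein manifold into $\C^{2n+3}$. Apply Theorem~\ref{thm:relative}~(i) on $X=bM$, with $r+2$ in place of $r$ and with any contact form whose Levi form is positive. By \eqref{eq:extension}, the map $F=(\epsilon_0Z,H)$ extends to $\ol M$ as a map of class $\cC^r$ which is holomorphic on $M$. The extension is an embedding because $Z$ is one. The function $|F|^2$ is strictly plurisubharmonic on $M$ and equals one on $bM$. Hence $F$ maps $M$ properly into the ball. This proves Theorem~\ref{thm:domain}.

For $M=\bB^{n+1}$ we may use $Z(z)=(z,e^{z_1})$ instead. Then $\epsilon_0e^{z_1}$ is a component of $F$, so $F$ is not rational. This proves Corollary~\ref{cor:balls}.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
Let $\Omega$ be the space of real polynomials on $\C^n\times\R$ whose terms have degrees between $3$ and $r$. Its dimension is the right-hand side of the asserted inequality. For $\omega\in\Omega$ consider the germ at $0$ of the hypersurface
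\[\Sigma_\omega\colon\quad v=|z|^2+t^2+\omega(z,t),\qquad w=t+iv .\]
It osculates the sphere $v=|z|^2+|w|^2$ to second order. Cutting off the difference in a small neighborhood of $0$ shows that the germ is part of a smooth compact strictly convex hypersurface. So by assumption there is a CR embedding $F\colon\Sigma_\omega\to\bS^{2N-1}$ of class $\cC^r$.

The CR equations on $\Sigma_\omega$ have the form $(\partial_{\ol z_j}+b_j\partial_t)F=0$ with $b_j(0)=0$. Hence the lowest order term in the Taylor polynomial of a CR map depends only on $z$ and $t$. Subtracting that term, with $t$ replaced by $w$, and repeating, we find a holomorphic polynomial map $P(z,w)$ of degree at most $r$ with $F-P=o(|(z,t)|^r)$ on $\Sigma_\omega$. Thus
\begin{equation}\label{eq:jet}
|P|^2-1=o(|(z,t)|^r)\quad\text{on }\Sigma_\omega .
\end{equation}
We have $\partial_v|P|^2(0)\neq0$. Otherwise $0$ would be a critical point of $|P|^2$, and by \eqref{eq:jet} the Hessian would vanish on $T_0\Sigma_\omega$. Then $|\partial_{z_1}P(0)|^2=\partial_{z_1}\partial_{\ol z_1}|P|^2(0)=0$, which is impossible for an immersion $F$.

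So $\{|P|^2=1\}$ is a graph over the variables $(z,t)$ near $0$. By \eqref{eq:jet}, the terms of degrees $3$ to $r$ of its graphing function are $\omega$. These terms depend smoothly on $P$ in the manifold
\[\{P:\ \deg P\leq r,\ |P(0)|=1,\ \partial_v|P|^2(0)\neq0\},\]
whose real dimension is less than $2N\binom{r+n+1}{n+1}$. We have obtained a smooth map from this manifold onto $\Omega$, and the inequality follows from Sard's theorem.\qed

\begin{thebibliography}{99}

\bibitem{Bou75} L.~Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp.~9.

\bibitem{BS76} L.~Boutet de Monvel and J.~Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976), 123--164.

\bibitem{Dor90} A.~Dor, \emph{Proper holomorphic maps between balls in one co-dimension}, Ark. Mat. 28 (1990), 49--100.

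\bibitem{DT06} S.~Dragomir and G.~Tomassini, \emph{Differential geometry and analysis on CR manifolds}, Progr. Math. 246, Birkh\"auser, 2006.

\bibitem{Far88} J.~J.~Faran, \emph{The nonimbeddability of real hypersurfaces in spheres}, Proc. Amer. Math. Soc. 103 (1988), 902--904.

\bibitem{FS74} G.~B.~Folland and E.~M.~Stein, \emph{Estimates for the $\ol\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974), 429--522.

\bibitem{For76} J.~E.~Forn{\ae}ss, \emph{Embedding strictly pseudoconvex domains in convex domains}, Amer. J. Math. 98 (1976), 529--569.

\bibitem{Fo86} F.~Forstneri\v{c}, \emph{Embedding strictly pseudoconvex domains into balls}, Trans. Amer. Math. Soc. 295 (1986), 347--368.

\bibitem{Fo89} F.~Forstneri\v{c}, \emph{Extending proper holomorphic mappings of positive codimension}, Invent. Math. 95 (1989), 31--61.

\bibitem{HHL25} H.~Herrmann, C.-Y.~Hsiao and B.~Lamel, \emph{Approximation of pseudohermitian structures via embeddings into spheres}, arXiv:2506.14033.

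\bibitem{HHMS23} H.~Herrmann, C.-Y.~Hsiao, G.~Marinescu and W.-C.~Shen, \emph{Semi-classical spectral asymptotics of Toeplitz operators on CR manifolds}, preprint, 2023.

\bibitem{Hs10} C.-Y.~Hsiao, \emph{Projections in several complex variables}, M\'em. Soc. Math. Fr. 123 (2010).

\bibitem{Hu99} X.~Huang, \emph{On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions}, J. Differential Geom. 51 (1999), 13--33.

\bibitem{Ka78} A.~K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem{Ko86} J.~J.~Kohn, \emph{The range of the tangential Cauchy--Riemann operator}, Duke Math. J. 53 (1986), 525--545.

\bibitem{KR65} J.~J.~Kohn and H.~Rossi, \emph{On the extension of holomorphic functions from the boundary of a complex manifold}, Ann. of Math. 81 (1965), 451--472.

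\bibitem{Lem82} L.~Lempert, \emph{Imbedding strictly pseudoconvex domains into a ball}, Amer. J. Math. 104 (1982), 901--904.

\bibitem{Lem90} L.~Lempert, \emph{Imbedding Cauchy--Riemann manifolds into a sphere}, Internat. J. Math. 1 (1990), 91--108.

\bibitem{LP} A.~Loi and G.~Placini, \emph{Any Sasakian structure is approximated by embeddings into spheres}, preprint, 2022.

\bibitem{Low85} E.~L{\o}w, \emph{Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls}, Math. Z. 190 (1985), 401--410.

\bibitem{Na54} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{St96} B.~Stens{\o}nes, \emph{Proper maps which are Lipschitz $\alpha$ up to the boundary}, J. Geom. Anal. 6 (1996), 317--339.

\end{thebibliography}

\end{document}
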